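\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{coro*}{Corollary}
\newtheorem*{prob*}{Problem}
\newcommand{\cR}{\mathcal R}
\newcommand{\diag}{\operatorname{diag}}

\title[A polynomial-time classification]{A polynomial-time classification of generalized pseudo-Anosov homeomorphisms via canonical Markov partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

\subsection*{Abstract}
A Markov partition of a generalized pseudo-Anosov homeomorphism is recorded by a finite combinatorial object, its geometric type. Cruz Diaz showed that realizability and conjugacy of geometric types are decidable, by exponential procedures. We decide realizability in linear time, and we compute in polynomial time a single canonical geometric type for each conjugacy class. The method extends to the much more concise input of a word in the mapping class group. It solves the conjugacy problem for pseudo-Anosov mapping classes, and for pseudo-Anosov braids, in time polynomial in both the word length and the complexity of the surface.

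\subsection*{The classification problem}
Surfaces are closed, connected and oriented, and homeomorphisms preserve the orientation. A \emph{generalized} pseudo-Anosov homeomorphism may have one-pronged singularities, called spines. The geometric type $T$ of a Markov partition with $n$ rectangles records how its $N$ horizontal sub-rectangles are sent to its $N$ vertical sub-rectangles. We call $N$ the \emph{size} of $T$. Two maps are conjugate if and only if they have partitions of the same type \cite[Theorem 3.1]{CD}. The rest of the classification problem posed in \cite{CD} is as follows.

\begin{prob*}\leavevmode
\begin{enumerate}
\item[I)] \textbf{Realization.} Decide, with a time bound, whether an abstract type is in the \emph{pseudo-Anosov class}, that is, whether it comes from such a partition.
\item[II)] \textbf{Conjugacy.} Decide efficiently whether two types in that class represent conjugate maps.
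\item[III)] \textbf{Canonical types.} Attach to each conjugacy class a minimal family of types that is computable from any type of the class, and from which all the others can be recovered.
\end{enumerate}
\end{prob*}

Item I is solved in \cite[Theorem 4.1]{CD} by inspecting the iterate $T^{6n}$, whose size is at least $\lambda^{6n}$, where $\lambda$ is the dilatation. Item II is solved in \cite[Theorem 7.2]{CD} by a reduction to B\'eguin's algorithm \cite{Be}. This takes exponentially many steps, as noted in \cite{CD2}. Item III is left open in \cite{CD}.

\subsection*{Presentation of results}
Realization needs no iterate of $T$. It depends only on the way $T$ moves the corners of the sub-rectangles.

\begin{main}\label{A}
Whether a geometric type of size $N$ is in the pseudo-Anosov class can be decided with $O(N)$ operations on integers of $O(\log N)$ bits. An explicit criterion is given in Theorem \ref{crit}.
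\end{main}

Items II and III are settled together, by a family with one element.

\begin{main}\label{B}
From a type $T$ in the pseudo-Anosov class one can compute, in time polynomial in its size, a geometric type $\Theta(T)$ of the same homeomorphism. Two types $T,T'$ represent conjugate homeomorphisms if and only if $\Theta(T)=\Theta(T')$.
\end{main}

The other types of the class are recovered by listing the abstract types and applying Theorems \ref{A} and \ref{B}.

A type has size at least $\lambda$, whereas $\lambda$ can be exponential in the length of a word that represents the map. The strongest form of Item II therefore asks for polynomial time on words, with the surface as part of the input. This also holds.

\begin{main}\label{C}
There is an algorithm that takes a surface of genus $g$ with $p$ marked points, where $3g-3+p\ge1$, and a word $\omega$ in the standard generators that represents a pseudo-Anosov mapping class. It returns a complete conjugacy invariant of that class in time polynomial in $g+p+|\omega|$. The same holds if the marked points are coloured and all maps must preserve the colours.
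\end{main}

\begin{coro*}
Conjugacy of pseudo-Anosov braids is decidable in time polynomial in the number of strands and the word length.
\end{coro*}

The main idea is to single out a canonical set of lengths on the stable separatrices, the \emph{records}. They form polynomially many orbits under multiplication by $\lambda$ (Lemma \ref{few}), and the first-return map at each of these lengths can be computed quickly. Theorem \ref{C} starts from the unstable foliation, which is supplied by the algorithm of Margalit, Strenner, Taylor and Yurtta\c{s} \cite{MSTY}. Theorems \ref{A} and \ref{B} do not use that algorithm.

\subsection*{Other classifications}
\subsubsection*{Markov partitions}
Geometric types are due to Bonatti, Langevin and Jeandenans \cite{BLJ}. Gluing rectangles along the iterates of their cuts, as we do in Section \ref{real}, is the method of de Carvalho and Hall \cite{dCH} and of Baik, Rafiqi and Wu \cite{BRW}. Our partitions are a variant of the construction by adapted graphs in \cite{CD,CD2}, and our records come from special first intersection points in the sense of those works.

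\subsubsection*{Mosher, Agol and periodic sequences}
Complete invariants given by cycles of elementary moves were found by Mosher \cite{Mo}, Fehrenbach and Los \cite{FL} and Agol \cite{Ag}. They do not come with a polynomial time bound.

\subsubsection*{Fast algorithms}
On a fixed surface, Bell \cite{Bell} placed the conjugacy problem in $\mathrm{NP}\cap\text{co-}\mathrm{NP}$, and Bell and Webb \cite{BW} determined the Nielsen--Thurston type in polynomial time. Polynomial-time conjugacy algorithms for a fixed surface have been announced by Bell and Webb and by Margalit, Strenner and Yurtta\c{s}. Bounds that are also polynomial in the surface were obtained for the Nielsen--Thurston type by Baroni \cite{Ba}, and for the invariant foliations in \cite{MSTY}, where fast conjugacy is mentioned as an expected application. We know of no earlier such bound for conjugacy. For braids, it is the pseudo-Anosov case of the goal set by Birman, Gebhardt and Gonz\'alez-Meneses \cite{BGG}.

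\subsection*{Some questions}
We have not optimized the exponents in Theorems \ref{B} and \ref{C}, and we do not know whether $\Theta$ can be computed in nearly linear time. We do not treat reducible mapping classes. In particular, our results do not settle the conjugacy problem for arbitrary braids.

\section{Preliminaries}

\subsection{The flat structure}
We use the standard theory of \cite{FLP,FM}. Let $f$ be a generalized pseudo-Anosov homeomorphism with dilatation $\lambda$. Let $P$ be a finite invariant set of marked points, possibly empty, which conjugacies must respect. The transverse measures make the surface a flat surface $X$ of area one, with changes of charts $z\mapsto\pm z+c$. Stable leaves are horizontal and $Df=\pm\diag(\lambda^{-1},\lambda)$. This structure is unique up to the \emph{rescalings} $\diag(t,t^{-1})$, and conjugacies are affine.

Let $\Sigma$ consist of $P$ and the cone points. If this set is empty, then $X$ is a torus and we put a fixed point in $\Sigma$. The choice is immaterial, since the translation between two fixed points commutes with $f$. A \emph{saddle connection} is a straight segment that meets $\Sigma$ exactly at its ends. None is horizontal or vertical, there is no closed leaf, and every infinite half-leaf is dense.

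There are $d\ge2$ horizontal separatrices at $\Sigma$, and as many vertical ones. They bound $2d$ \emph{quadrants}. On the set of quadrants we have two \emph{reflections}, one across horizontal and one across vertical separatrices.

Let $\Gamma_\ell$ be the union of the open initial segments of length $\ell$ of the horizontal separatrices. A point of $\Gamma_\ell$ together with a vertical direction belongs to one of $2d$ copies of $(0,\ell)$, one for each quadrant. We orient each copy using its vertical direction and the orientation of $X$. The first-return map of vertical leaves is then an interval exchange $E_\ell$. Its maximal intervals of continuity sweep out rectangles, called \emph{strips}.

\subsection{Geometric types}
A geometric type is $T=(n,\{(h_i,v_i)\}_{i=1}^n,\rho,\epsilon)$, where the positive integers $h_i,v_i$ satisfy $\sum h_i=\sum v_i=N$, the map $\rho$ is a bijection from $\{(i,j):1\le j\le h_i\}$ to $\{(k,l):1\le l\le v_k\}$, and $\epsilon(i,j)=\pm1$. A Markov partition $\cR=\{R_i\}$ with oriented rectangles has type $T$ if $f$ sends the $j$-th horizontal sub-rectangle $H^i_j$ of $R_i$ to the $l$-th vertical sub-rectangle $V^k_l$ of $R_k$, where $(k,l)=\rho(i,j)$, and $\epsilon(i,j)$ is its effect on the vertical orientation. The incidence matrix $A$ has entries $a_{ik}=\#\{j:\rho(i,j)=(k,\cdot)\}$. It is \emph{mixing} if some power of it is positive.

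Rectangles have embedded interiors, and a side may be folded at a spine, as in \cite[Chapter 4]{CD}. A partition into rectangles is Markov if and only if its horizontal boundary $\partial^s\cR$ is mapped into itself by $f$ and its vertical boundary $\partial^u\cR$ is mapped into itself by $f^{-1}$.

\subsection{Computing first-return maps}
Numbers lie in $K=\mathbb Q(\lambda)$. They are stored through the minimal polynomial of $\lambda$ and their rational coordinates in the power basis. Factoring rational polynomials takes polynomial time \cite{LLL}. So do arithmetic, comparison, integer parts, linear algebra and linear programming over $K$ \cite{Bel}.

All our polynomials are universal. We call a positive quantity \emph{moderate} if the absolute value of its logarithm is bounded by a polynomial in the size of the input. By Liouville's inequality, positive elements of $K$ of polynomial size are moderate.

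Long words are stored as straight-line programs, that is, as lists of words each of which is a letter or the concatenation of two earlier ones. Any additive function of such a word can be evaluated in polynomial time.

The next lemma is Zorich's acceleration of Rauzy induction \cite{Zo}. Its running time analysis follows \cite{AHT,EN}.

\begin{lemm}\label{induce}
Let $E$ be an interval exchange and $Y$ a finite union of intervals, both defined over $K$. Suppose that every orbit enters $Y$ within $B$ steps. Subdivide the intervals of $E$ at $\partial Y$ and $E^{-1}(\partial Y)$. In time polynomial in $\log B$ and the size of the data, one can compute the first-return map to $Y$, the maximal intervals on which the itinerary up to the return is constant, and these itineraries.
\end{lemm}

\begin{proof}
Reorder the intervals so that $Y=[0,y)$. Then $y$ is an endpoint in both the domain partition and the image partition. A step of Rauzy induction compares the last intervals of these two partitions. The longer one (the winner) is shortened by the length of the other (the loser), and the itinerary of the loser is concatenated with that of the winner. If the lengths are equal, the two intervals merge. They are never the same interval before $y$ is reached, because its points would never enter $Y$. The process stops at $[0,y)$.

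At each stage the original vector of lengths is $C$ times the current one, where $C$ counts the visits of the itineraries. Its entries are at most $B+1$. Its columns are independent, since it arises from the identity by adding columns to one another and deleting columns. So the itineraries are distinct, and by Cramer's rule all lengths have polynomial size.

During a maximal run with the same winner, the losers repeat periodically. The run can thus be performed with one division with remainder and one incomplete period. Consider the runs between two mergers, and let $a_j,a_j'$ be the lengths of the winner before and after the $j$-th run. The previous winner is the first loser of this run, so
\[
a_j\ge a_j'+a_{j-1}'\ge2\sqrt{a_j'a_{j-1}'}.
\]
The run therefore divides the product of all lengths by at least $2\sqrt{a'_{j-1}/a'_j}$. The square roots telescope and all lengths are moderate, so there are polynomially many runs.
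\end{proof}

\section{The pseudo-Anosov class of geometric types}\label{real}

The objective of this section is to prove Theorem \ref{A}.

\subsection{The corner criterion}
Think of the $H^i_j$ and the $V^k_l$ as abstract rectangles, each with its own four corners. The type gives a bijection $\phi$ from the corners of the $H$'s to those of the $V$'s. It includes a half turn when $\epsilon=-1$. A corner is \emph{outer} if it is a corner of some $R_i$, and \emph{inner} otherwise. Each corner of $R_i$ is an outer corner of exactly one $H$ and of exactly one $V$.

Let $Q$ be the set of inner corners of the $H$'s. Apply $\phi$ to $q\in Q$. If the result is outer, regard it as a corner of an $H$ and apply $\phi$ again. As $\phi$ is injective, after some number $r(q)\le4n+1$ of steps we reach an inner corner $\kappa(q)$ of a $V$. The map $\kappa$ is a bijection from $Q$ to the inner corners of the $V$'s.

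Let $\alpha$ exchange the two elements of $Q$ at each end of a cut between consecutive $H$'s. Let $\beta$ do the same for the $V$'s, and put $\gamma=\kappa^{-1}\beta\kappa$.

\begin{theo}\label{crit}
The type $T$ is in the pseudo-Anosov class if and only if $A$ is mixing, $N>n$, and every $q\in Q$ satisfies
\begin{equation}\label{square}
\alpha\gamma q=\gamma\alpha q\ne q,\qquad r(q)+r(\alpha\gamma q)=r(\alpha q)+r(\gamma q).
\end{equation}
\end{theo}

The horseshoe fails the first condition in \eqref{square}. The baker's map passes the first and fails the second.

\subsection{The criterion is necessary}
Suppose that $(f,\cR)$ has type $T$. Then $A$ is mixing, and $N>n$ because $\lambda>1$. A corner is a quadrant at some point of $X$, bounded by a horizontal and a vertical germ of ray. For any such quadrant $q$, let $a(q)$ be the least $k$ for which the horizontal ray of $f^kq$ lies in $\partial^s\cR$. Let $b(q)$ be the greatest $k$ for which its vertical ray lies in $\partial^u\cR$. Applying $f$ lowers both numbers by one.

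An element $q$ of $Q$ has $a(q)=1$ and $b(q)=r(q)-1$. Hence an orbit of quadrants contains at most one element of $Q$, and $r$ agrees with the $f$-invariant function $b-a+2$. Since $a(q)$ is finite, the vertex of $q$ is not periodic. It is therefore a regular point, and its four quadrants lie in four different orbits.

On these four orbits $\alpha$ acts as the reflection across the horizontal ray and $\gamma$ as the reflection across the vertical ray. This gives the first condition. The second holds because $a$ depends only on the horizontal ray and $b$ only on the vertical ray.

\subsection{The criterion is sufficient}
Let $\lambda>1$ be the spectral radius of $A$, and take positive solutions of
\[
\lambda w_k=\sum_ia_{ik}w_i,\qquad \lambda t_i=\sum_ka_{ik}t_k .
\]
The disjoint rectangles $R_i=[0,w_i]\times[0,t_i]$ can then be divided so that $\phi:H^i_j\to V^k_l$ is affine with linear part $\epsilon(i,j)\diag(\lambda^{-1},\lambda)$.

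Let $\mathcal B$ be the disjoint union of the $2n$ horizontal sides of the $R_i$. The map $\phi$ contracts each side into $\mathcal B$. The rest of $\mathcal B$ consists of the images of the two copies of each horizontal cut. Call these images, and all their iterates under $\phi$, \emph{tiles}. Glue the two $k$-th images of each cut by the isometry $\iota$ that comes from the cut. It reverses the boundary orientation.

The tiles have disjoint interiors. They cover $\mathcal B$, in a locally finite way, except for the set $\Pi=\bigcap_k\phi^k(\mathcal B)$. This set consists of periodic points, at most one on each side.

\begin{lemm}\label{glue}
If \eqref{square} holds, then $\iota$ extends to an isometric pairing of finitely many intervals that partition $\mathcal B$. This pairing is computable in polynomial time.
\end{lemm}

\begin{proof}
The ends of the tiles are the one-sided germs $e_k(q)=\phi^k(q)$, for $q\in Q$ and $k\ge1$, and $\iota\, e_k(q)=e_k(\alpha q)$. Let $k\ge\max r$. By the definition of $\gamma$, the germ $e_k(q)$ is adjacent to $e_{k'}(\gamma q)$, where $k'=k-r(q)+r(\gamma q)$. Likewise $e_k(\alpha q)$ is adjacent to $e_{k''}(\gamma\alpha q)$, where $k''=k-r(\alpha q)+r(\gamma\alpha q)$.

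By \eqref{square} we have $k''=k'$, and the last germ is $\iota\,e_{k'}(\gamma q)$. So $\iota$ extends isometrically across the point carrying $e_k(q)$. It does not fix that point, because $\alpha q\ne\gamma q$.

These points and the interiors of the tiles form a set with finite complement. On it, $\iota$ is an involution without fixed points and a local isometry that reverses the orientation. It therefore exchanges the components of this set in pairs.

Each component has an end outside $\Pi$. That end is some $e_k(q)$ with $k<\max r$, and it determines $\iota$ on the component. All these data, and $\Pi$, are found by $O(n)$ iterations of affine maps over $K$.
\end{proof}

Condition \eqref{square} is unchanged when $\phi$ is replaced by $\phi^{-1}$ and the two directions are exchanged. So the vertical sides are also glued along finitely many intervals. We obtain a closed oriented flat surface $X$.

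The map $\phi$ sends the identifications between the $H$'s exactly to those between the $V$'s. This holds by construction on the cuts and on the interiors of the tiles, and by continuity everywhere. Thus $\phi$ induces an affine homeomorphism $f$ of $X$ with derivative $\pm\diag(\lambda^{-1},\lambda)$. The surface is connected because $A$ is mixing, and the $R_i$ form a Markov partition of type $T$. This proves Theorem \ref{crit}.

\begin{proof}[Proof of Theorem \ref{A}]
The paths that define $\kappa$ are disjoint, so $\kappa$, $r$ and condition \eqref{square} are computed with $O(N)$ operations. The matrix $A$ is mixing when its graph, which has $N$ edges, is strongly connected and aperiodic. Breadth-first search tests both properties in linear time.
\end{proof}

\begin{rema}
If folded sides are not allowed, one must also check that no two paired tiles lie on the same side. For this it suffices to compare their images under the $2n$-th iterate of the map induced on sides.
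\end{rema}

\section{Canonical Markov partitions and canonical scales}

\subsection{A partition for every scale}
Let $\delta^u(\ell)$ consist of the vertical separatrices, each followed until it first meets $\Gamma_\ell$. Let $\delta^s(\ell)$ consist of the horizontal separatrices, each followed until it first meets the interior of a segment of $\delta^u(\ell)$.

\begin{prop}\label{partition}
The graph $\delta^s(\ell)\cup\delta^u(\ell)$ bounds a Markov partition $\cR(\ell)$ with $m=3d/2$ rectangles. Points of $\Sigma$ occur only at corners, and $f\cR(\ell)=\cR(\ell/\lambda)$.
\end{prop}

\begin{proof}
We have $\Gamma_\ell\subset\delta^s(\ell)$. The two families of segments have disjoint interiors, and the far end of each segment is interior to a segment of the other family. So the graph has $2d$ T-junctions and no other vertex outside $\Sigma$.

The complementary regions are flat and have only right-angled corners, $6d$ in all. As there is no closed leaf, the Gauss--Bonnet formula shows that each region is a rectangle.

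The construction commutes with $f$, and $f\Gamma_\ell=\Gamma_{\ell/\lambda}$. As $\ell$ decreases, $\delta^u(\ell)$ grows, and hence $\delta^s(\ell)$ shrinks. This is the Markov property.
\end{proof}

Throughout the rest of the paper we put
\[
\Delta=\lambda^{6m^2}.
\]

\begin{lemm}\label{est}
We have $\Delta\ge3^6$, and the following hold.
\begin{enumerate}
\item[i)] A saddle connection of width $x$ and height $y$ satisfies $xy\ge1/\Delta$.
\item[ii)] A horizontal and a vertical segment meet if the product of their lengths is at least $\Delta$.
\item[iii)] Two transverse straight segments of lengths $L,L'$ cross at most $2(1+10L\sqrt\Delta)(1+10L'\sqrt\Delta)$ times.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\mu=\lambda^{m^2}$. By Wielandt's bound, the $m^2$-th power of the incidence matrix of $\cR(\ell)$ is positive. Hence $\mu\ge m\ge3$, and the extreme widths $w_\pm$ and heights $t_\pm$ of the rectangles satisfy $w_+\le\mu w_-$ and $t_+\le\mu t_-$. The area is one, so $w_-t_-\ge1/(m\mu^2)$ and $w_+t_+\le\mu^2$.

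\textbf{Item i).} After applying a power of $f$ we may assume that $w_-/\lambda\le x<w_-$. The saddle connection starts at a corner of a rectangle, so $y\ge t_-$. Thus $xy\ge1/(\lambda m\mu^2)\ge1/\Delta$.

\textbf{Item ii).} Since $\Delta>4\lambda\mu w_+t_+$, after applying a power of $f$ the lengths exceed $2w_+$ and $2\mu t_+$ respectively. The first segment crosses some rectangle $R_i$ from side to side. The second crosses some $f^{m^2}(R_j)$ from bottom to top, and hence crosses $R_i$.

\textbf{Item iii).} By Item i), saddle connections are longer than $\Delta^{-1/2}$. So are closed regular geodesics, because their cylinders are bounded by saddle connections. Consequently, every ball of radius at most $\Delta^{-1/2}/10$ that avoids $\Sigma$ is an embedded Euclidean disc, and the ball of radius $\Delta^{-1/2}/2$ about a point of $\Sigma$ is an embedded cone. Two intersecting segments of length at most $\Delta^{-1/2}/10$ lie in such a disc or cone, so they cross at most twice. Cut the given segments into pieces of this length.
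\end{proof}

\subsection{Records}
A point where a horizontal separatrix meets a vertical one has \emph{coordinates} $(x,y)$, its distances from their origins. The pair $(x,y)$ is a \emph{record} if no other such pair $(x',y')$ has $x'\le x$ and $y'\le y$. Let $W$ be the set of first coordinates of records. Only finitely many pairs lie below a given one, so $W$ is not empty. Clearly $\lambda W=W$.

\begin{lemm}\label{few}
An interval $[a,2a]$ contains at most $2d$ elements of $W$. Hence $W$ has at most $2d\lceil\log_2\lambda\rceil$ orbits under multiplication by $\lambda$.
\end{lemm}

\begin{proof}
Otherwise there are records $(x,y)$ and $(x',y')$, with $x'<x\le2x'$, that are realized on the same vertical separatrix $\sigma$ by horizontal separatrices $e,e'$ arriving from the same side. Necessarily $y<y'$.

Consider the horizontal segments of length $x'$ that leave $\sigma$ on that side at heights in $(0,y')$. They avoid $\Sigma$, since $(x',y')$ is a record. So they sweep out an immersed rectangle. Its far side is a vertical separatrix from the origin of $e'$, and it meets $e$ at a point with coordinates $(x-x',y'-y)$. As $x-x'\le x'$ and $y'-y<y'$, the pair $(x',y')$ is not a record.
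\end{proof}

\subsection{Presentations and the code}

\begin{defi}
A \emph{presentation} of $f$ at scale $\ell$ consists of the minimal polynomial of $\lambda$, the exchange $E_\ell$, the heights of its strips, the two reflections, the permutation of the quadrants by $f$, and the list of quadrants at points of $P$, with their colours. All lengths are required to lie in $K$.
\end{defi}

A presentation determines $f$ up to conjugacy. Indeed, it gives the dimensions of the strips and the gluing of their horizontal sides. The strips on the two sides of a vertical ray issuing from $\Gamma_\ell$ are listed by two one-sided orbits of $E_\ell$, and their heights then give the gluing of the vertical sides. This determines $X$. Finally, $f$ is determined by its derivative and the image of one quadrant.

\begin{prop}\label{code}
From a presentation one can compute the following in polynomial time.
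\begin{enumerate}
\item[i)] For any union $\Gamma$ of open initial segments of the horizontal separatrices, with given lengths in $K$: the first-return map to $\Gamma$, its heights, and the coordinates of the first intersection of each vertical separatrix with $\Gamma$.
\item[ii)] A representative of each orbit of $W$.
\item[iii)] A complete conjugacy invariant of $f$, which we call its \emph{code}.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $\Delta$ is moderate and that $\lambda^{m^2}\ge3$.

\textbf{Item i).} Applying a power of $f$ with polynomially bounded exponent, we may assume that $\Gamma\subset\Gamma_\ell$. By Lemma \ref{est} ii), a vertical leaf reaches $\Gamma$ within moderate length. By Lemma \ref{est} iii), it crosses $\Gamma_\ell$ at most a moderate number of times on the way. So Lemma \ref{induce} applies, and heights are sums along itineraries.

A vertical separatrix is a one-sided limit of leaves. We follow the corresponding one-sided orbit until it lands in the interior of $\Gamma$. This takes at most $d+1$ returns, since it passes each far endpoint of $\Gamma$ at most once.

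\textbf{Item ii).} Given $\ell'\le\ell$, consider the first intersections of the vertical separatrices with $\Gamma_{\ell'}$. Take those with least $y$, and among them one with least $x$. Its coordinates form a record. No record has first coordinate in $(x,\ell')$, because its second coordinate would be smaller than $y$. So $x$ is the largest element of $W$ below $\ell'$.

Start from $\ell'=\ell$ and repeat with $\ell'=x$ until a whole period has been covered. Lemma \ref{few} bounds the number of rounds. Every $x$ is reached by a moderate number of steps of the original exchange $E_\ell$, so the sizes of the numbers stay polynomially bounded.

\textbf{Item iii).} For each $x\in W$ compute the presentation at scale $x$, and rescale so that $x=1$. For each choice of a first quadrant, number the quadrants by a breadth-first search. From each quadrant the search follows the two reflections and then the intervals of $E_x$ in order. It reaches every quadrant because leaves are dense.

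The code is the lexicographically least of the numbered presentations so obtained. The scales $x$ and $\lambda x$ give the same ones, so polynomially many have to be compared. Conjugate maps have the same code, since conjugacies are affine. Maps with the same code have a common presentation, and are therefore conjugate.
\end{proof}

\section{The canonical geometric type}

In this section we prove Theorem \ref{B}. Let $T$ be in the pseudo-Anosov class, realized by the pair $(f,\cR)$ built in Section \ref{real}. Note that $\lambda\le N$ and $\lambda^{n^2}\ge2$.

\subsection{From a type to a presentation}
By Lemma \ref{glue} we can compute $X$ as a union of rectangles with explicit gluings. From this we read the cone points, and we see that $d$ is polynomial in $N$.

If there is no cone point we need a fixed point. A fixed point either is the fixed point of one of the affine branches of $\phi$, or comes from a periodic point on a side. We test these candidates.

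Choose $\ell\in K$ so small that each segment of $\Gamma_\ell$ lies in a single rectangle. The first-return map to $\Gamma_\ell\cup\partial^s\cR$ and its heights are read from the rectangles. Lemmas \ref{induce} and \ref{est} then give $E_\ell$ and its heights, as in Proposition \ref{code} i). The map $\phi$ gives the permutation of the quadrants. We thus obtain a presentation in polynomial time. The same construction works with the two directions exchanged.

\subsection{The size of the canonical partitions}
The partition $\cR(\ell)$ has few rectangles, but we must also show that it has few sub-rectangles. The reason is that a type of size $N$ allows only a limited amount of spiralling. Put $M=10N^3$.

\begin{lemm}\label{twist}
Suppose that the horizontal segments of length less than $R$ issuing from a vertical segment, on either side, avoid $\Sigma$. If this vertical segment crosses a horizontal segment of length $x$ twice in the same direction, then $x\ge R/M$.
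\end{lemm}

\begin{proof}
We first show that an embedded flat cylinder of area $a$, whose core has width $x$ and height $y$, satisfies $a\le Mxy$. Let $Z$ be the set of points $z$ such that the immersed box centred at $z$, of width $4x$ and height $4y$, lies in the cylinder. The area of $Z$ is at least $a-8xy$.

For generic $z\in Z$, let $R_k(z)$ be the rectangle of $f^k\cR$ that contains $z$. Its interior is embedded, so it cannot be both wider than $x$ and taller than $y$. Choose $k$ so that $R_k(z)$ is wider than $x$ and $R_{k+1}(z)$ is not. The component of their intersection that contains $z$ has width at most $x$ and height at most $y$. It equals $f^k(V)$ for a vertical sub-rectangle $V$ of $\cR$.

If $V$ has area $v$, at most $1+\ln(xy/v)/\ln\lambda$ of its iterates satisfy these two bounds. Their total area is at most $xy\,(1+1/(e\ln\lambda))\le2n^2xy$. Summing over $V$ gives $a\le(2n^2N+8)xy\le Mxy$.

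Now let the two crossings be at horizontal distance $x<R$ and at vertical distance $y$. The neighbourhood of the vertical segment closes up into a family of closed geodesics of width $x$ and height $y$, with horizontal extent at least $R$. If they cover their primitive cores $j$ times, the cylinder has area at least $Ry/j$. Hence $Ry/j\le Mxy/j^2$, and $x\ge R/M$.
\end{proof}

\begin{prop}\label{size}
For every $\ell$, the size of the type of $\cR(\ell)$ is bounded by a polynomial in $N$.
\end{prop}

\begin{proof}
We first bound the width $w$ of a rectangle of $\cR(\ell)$. The far ends of $\delta^u(\ell)$ lie on $\Gamma_\ell$. Suppose that a vertical leaf leaves a rectangle at distance more than $\ell$ from both of its vertical sides. Then it crosses $\delta^s(\ell)$ beyond $\Gamma_\ell$. The two horizontal sides that meet there both run from a point at distance less than $\ell$ from the origin of the separatrix to the far end of the segment. So the distances from the leaf to the vertical sides change by less than $\ell$.

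Assume that $w>(4m+2)\ell$, and follow the leaf through the centre of the rectangle for $2m$ such transitions. It stays at distance more than $w/2-2m\ell$ from the vertical sides. It crosses some rectangle twice in the same direction, with horizontal offset less than $2m\ell$. Lemma \ref{twist} gives $w/2-2m\ell\le2m\ell M$. In all cases $w\le8mM\ell$, so the segments of $\delta^s(\ell)$ have length at most $9mM\ell$.

The interior of a segment of $\delta^u(\ell)$ avoids $\Gamma_\ell$, so Lemma \ref{twist} applies to it with $R=\ell$. Its crossings with a given horizontal separatrix, in a given direction, are therefore at least $\ell/M$ apart. Hence the interior of $\delta^u(\ell)$ meets $f^{-1}\delta^s(\ell)$ at most $2d^2(1+9\lambda mM^2)$ times. The horizontal sub-rectangles are the faces of the union of these two graphs.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Compute representatives $\ell$ of the orbits of $W$. For each of them, Proposition \ref{code} i) gives the lengths of the segments of $\delta^u=\delta^u(\ell)$. Applied with the directions exchanged, it then gives those of $\delta^s=\delta^s(\ell)$.

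Using the first-return map to $\delta^s$, list the intersections of $f\delta^u$ with $\delta^s$ one at a time, each with its two coordinates and its crossing direction. By Proposition \ref{size} this takes polynomial time. The list determines the embedded graph $\delta^s\cup f\delta^u$, whose faces are the vertical sub-rectangles. It also determines the image of that graph under $f^{-1}$, whose faces are the horizontal ones. Both graphs contain $\delta^s\cup\delta^u$, so we can read off the type of $\cR(\ell)$ for any numbering and orientation of the rectangles.

Choose a first rectangle and an orientation of it. Number the others by a breadth-first search that follows the horizontal sub-rectangles from bottom to top. Orient each new rectangle so that $\epsilon=1$ on the sub-rectangle through which it was found. Let $\Theta(T)$ be the lexicographically least type obtained in this way, over all $\ell$ and all $2m$ initial choices.

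This is a type of $f$, and it depends only on the conjugacy class of $f$. Conversely, maps with a common type are conjugate \cite[Theorem 3.1]{CD}. \qed

\section{The conjugacy problem for words}

In this section we prove Theorem \ref{C}. Let $S$ be a surface of genus $g$ with a set $P$ of $p$ marked points. Fix the standard pants decomposition of $S\setminus P$, with base curves $c_1,c_2,\dots$. The \emph{standard generators} are the usual Dehn twists and half-twists, about curves with bounded Dehn--Thurston coordinates. Each of them multiplies the size of these coordinates by at most a universal factor.

Let $f$ be the pseudo-Anosov representative of $\omega$. It is unique up to conjugacy, and all its spines lie in $P$. The Euler--Poincar\'e formula gives $d\le12g-12+4p$. Since $\log\lambda=O(|\omega|)$, the constant $\Delta$ is moderate. It suffices to compute the code of $f$.

\begin{theo}[{\cite[Main Theorem and Theorem 1.1]{MSTY}}]
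In time polynomial in $g+p+|\omega|$ one can compute a Dehn--Thurston train track $\tau$ and a rational matrix acting on its weights, with the following property. The largest real eigenvalue of the matrix is $\lambda$, and any corresponding eigenvector in the cone of measures of $\tau$ represents the unstable foliation of $f$.
\end{theo}

We find such an eigenvector by linear programming over $K$. We scale it to have entries in $\mathbb Z[\lambda]$ and delete the branches of weight zero. We rescale $X$ so that widths are measured by these weights. The heights, the set $\Sigma$ and the action of $f$ on separatrices are still unknown.

The completion $\widetilde X$ of the universal cover of $X\setminus P$ is a CAT(0) space. A simple closed curve $c$ has a geodesic representative $c^*$ made of saddle connections, no two of which cross. Transverse crossings between the interiors of saddle connections of two such geodesics are essential intersections; see \cite[\S2]{DLR}. Let $x(c)$ and $y(c)$ be the total width and the total height of $c^*$.

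\subsection{The base curves have moderate flat length}
The next lemma is close to the bounded slope lemma of \cite{MSTY}, but it also counts crossings.

\begin{lemm}\label{cross}
Let $\sigma,\sigma'$ be saddle connections with widths and heights $(x,y)$ and $(x',y')$. If $xy'\ge\Delta^8x'y$, then their interiors cross at least $xy'/\Delta^3$ times.
\end{lemm}

\begin{proof}
Rescale so that the slopes are $s$ and $1/s$, where $s\le\Delta^{-4}$. By Lemma \ref{est} i) we have $x,y'\ge\Delta$.

Consider a piece of $\sigma$ of width $\Delta$. At most one of its points is joined to $\Sigma$ by a vertical segment of length at most $s\Delta$. Indeed, two consecutive such points would give a saddle connection of width at most $\Delta$ and height at most $3s\Delta$, contrary to Lemma \ref{est} i). So one third of the piece is the diagonal of an immersed rectangle, of width $\Delta/3$ and height $s\Delta/3$, that avoids $\Sigma$. The symmetric statement holds for a piece of $\sigma'$ of height $\Delta$.

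The middle thirds of the long medians of these two rectangles have length $\Delta/9$. They meet, by Lemma \ref{est} ii). Developed from the meeting point, the two thin rectangles form a cross, so their diagonals cross. There are at least $xy'/(4\Delta^2)$ pairs of pieces, and each gives a crossing.
\end{proof}

\begin{prop}\label{length}
For every simple closed curve $c$ we have $x(c)\,y(c)\le i(c,f^{-k}c)$, where $k=48m^2$. In particular, the geodesics $c_i^*$ have moderate length, and their saddle connections have moderate slope.
\end{prop}

\begin{proof}
Let $\sigma,\sigma'$ be saddle connections of $c^*$. They do not cross, so by Lemma \ref{cross} the ratio of their slopes lies between $\Delta^{-8}$ and $\Delta^8$. Since $\lambda^k=\Delta^8$, the lemma applies to $f^{-k}\sigma$ and $\sigma'$. They cross at least $\Delta^5xy'\ge xy'$ times. Summing over all pairs gives the inequality.

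For $c=c_i$, the right-hand side is at most exponential in $k|\omega|$, and $x(c_i)$ is a positive weight of $\tau$. So $y(c_i)$ is moderate. The bound on the slopes follows from Lemma \ref{est} i).
\end{proof}

\subsection{Finding a horizontal segment}
Thicken $\tau$ into bands foliated by leaves, and choose one tie across each band. The curve $c_1$ meets the bands in a single tie $I$, of length $x(c_1)$.

In the universal covers, the leaves that avoid the cusps correspond to the regular vertical leaves of $\widetilde X$. The correspondence is equivariant and preserves the transverse measure. In both pictures a leaf meets a lift of a base curve exactly when it separates the ends of that lift, and it then meets it once. In particular, a subinterval $J$ of $I$ corresponds to an arc $J^*$ of $c_1^*$ with the same width. The order in which a leaf meets the lifts of the base curves is determined by their ends. So it is the same in both pictures, except that geodesic lifts may be met simultaneously.

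By Proposition \ref{length} we can fix in advance a moderate integer $\Lambda\ge\Delta$ that bounds $1/x(c_1)$ and the ratio of length to width along $c_1^*$. Consider the three subintervals
\[
J_j=(j\Lambda^{-3},\ j\Lambda^{-3}+\Lambda^{-6})\subset I,\qquad j=1,2,3.
\]
Call $J_j$ \emph{good} if $J_j^*$ is at distance more than $\Lambda^{-4}$ from $\Sigma$.

\begin{lemm}\label{good}
At least two of the $J_j$ are good. If $J$ is good, its first-return map coincides with that of a horizontal segment $J^h\subset X\setminus\Sigma$. The loops traced by returning leaves have the same classes in $\pi_1(S\setminus P)$ in both pictures.
\end{lemm}

\begin{proof}
On one lift of $c_1^*$, the three arcs lie in a segment of length at most $3\Lambda^{-2}$, and they are at least $\Lambda^{-3}/2$ apart. Suppose that two of them are within $\Lambda^{-4}$ of points over $\Sigma$. These points coincide, because saddle connections are longer than $\Lambda^{-1/2}$. The two arcs are then within $2\Lambda^{-4}$ of each other, which is impossible.

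A good arc $J^*$ has length at most $\Lambda^{-5}$. It is therefore the diagonal of a rectangle inside an embedded Euclidean disc. Let $J^h$ be the horizontal median of that rectangle. The lifts of $J^*$ are disjoint, so leaves meet them in the same order as they meet the lifts of $J$, and also in the same order as the lifts of $J^h$.
\end{proof}

From now on $J$ is good. Apply Lemma \ref{induce} to the first-return map to all the ties, with $Y$ equal to $J$ taken with both directions. We check its hypothesis. By Lemma \ref{est} and Proposition \ref{length}, a leaf crosses the base curves at most a moderate number of times before it reaches $J$. Between two such crossings it takes a bounded number of steps in a pair of pants, and it turns around the annuli at most a moderate number of times, since the number of turns is bounded by one plus a ratio of weights. We thus obtain the return map $E_J$ and its itineraries in polynomial time.

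\subsection{Finding the separatrices}
The itinerary of $E_J$ changes at a point $u$ exactly when the leaf from $u$ meets a cusp or an endpoint of $J$ before returning. In the universal cover, a train path is determined by its ends \cite{PH}. So these are exactly the points where the class of the returning loop changes.

In $X$, that class changes exactly when the ray from $u$ meets $\Sigma$ or an endpoint of $J^h$. To see this in the first case, note that nearby rays leave the point of $\widetilde X$ along two different separatrices, and these cannot meet the same lift of $J^h$.

Leaves through cusps cross $I$ at positions in $\mathbb Z[\lambda]$, whereas the endpoints of $J$ are non-integral rational numbers. So the endpoints of $J$ lie on regular leaves and the two cases exclude each other. We recognize the second by the fact that a one-sided limit of $E_J$ at $u$ is an endpoint of $J$. The remaining $d$ points $u$ correspond to the vertical separatrices.

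Let $\ell$ be one third of the least length of an interval of constant itinerary. For each of these $d$ points, the intervals $(u-\ell,u)$ and $(u,u+\ell)$ flow within their rectangles onto the two segments of $\Gamma_\ell$ adjacent to the separatrix. This identifies the $2d$ intervals with the quadrants. One reflection exchanges the two intervals at $u$. The other exchanges an interval with the one at the opposite end of its rectangle.

Inducing $E_J$ on the union of these intervals gives $E_\ell$, and inducing again gives $E_{\ell/\lambda}$. Lemma \ref{est} provides the bound $B$ in both cases.

The points of $\Sigma$ are the orbits of the two reflections, and the loop around each of them is a product of known itineraries. If $P\neq\emptyset$, the point lies in $P$ exactly when this loop is nontrivial in the free group $\pi_1(S\setminus P)$. For a straight-line program this is decidable in polynomial time \cite{Lo,Sc}, uniformly in the rank, after embedding the group in the free group of rank two. The homology class of the loop then tells us which point of $P$ it is.

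\subsection{Finding the permutation and the heights}
Let $G_\ell$ be the embedded graph with a vertex for each segment of $\Gamma_\ell$ and an edge for each strip. Its faces are discs, each containing at most one point of $\Sigma$. From the itineraries we know the classes in $H_1(S\setminus P)$ of the cycles of $G_\ell$ and of $G_{\ell/\lambda}$.

Call a permutation $\pi$ of the quadrants a \emph{candidate} if it commutes with the reflections, preserves $P$, and carries $E_\ell$ to $E_{\ell/\lambda}$ after division of lengths by $\lambda$. A candidate is determined by the image of one quadrant, so we can list them all. Each induces an isomorphism $G_\ell\to G_{\ell/\lambda}$ that preserves cyclic orders. The action $f_*$ on $H_1(S\setminus P)$ is computed from $\omega$.

\begin{lemm}
The permutation induced by $f$ is the only candidate such that $[\pi z]=f_*[z]$ for all cycles $z$ of $G_\ell$.
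\end{lemm}

\begin{proof}
It clearly has this property. If $\pi$ also has it, then $f^{-1}\pi$ is an automorphism of $G_\ell$ that preserves cyclic orders and permutes the faces containing points of $P$. It extends to a periodic homeomorphism of $(S,P)$ that acts trivially on $H_1(S\setminus P)$. The Lefschetz number of this map on $S\setminus P$ is $\chi(S\setminus P)<0$, whereas the fixed points of a nontrivial periodic map have index $+1$. So the map is the identity.
\end{proof}

We now know the strip $f(\sigma)$ of $E_{\ell/\lambda}$ for each strip $\sigma$ of $E_\ell$. Every itinerary $\sigma_1\cdots\sigma_k$ of a leaf of $f(\sigma)$ through the strips of $E_\ell$ gives an equation for the heights:
\begin{equation}\label{heights}
\lambda\,t(\sigma)=t(\sigma_1)+\dots+t(\sigma_k).
\end{equation}

\begin{lemm}
The solutions of the system \eqref{heights} form a line.
\end{lemm}

\begin{proof}
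The true heights form a positive solution. Given another solution, subtract a multiple of the true one so that the difference is nonnegative and vanishes at some strip $\sigma$. By \eqref{heights} and induction, the difference vanishes on every strip visited by a generic leaf of $f^k(\sigma)$, for all $k$. By Lemma \ref{est} ii), these are all the strips.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Solve \eqref{heights} over $K$ and normalize the area to one. For a good interval $J$ this completes a presentation of $f$ in polynomial time, and Proposition \ref{code} gives the code.

We do not know which intervals are good. We therefore run the procedure on $J_1$, $J_2$ and $J_3$, and stop any run that exceeds the polynomial time bound. By Lemma \ref{good}, at least two runs return the code of $f$, and we output the majority value. Colours are recorded in the presentation, so the coloured case is included.
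\end{proof}

\begin{proof}[Proof of the Corollary]
The braid group on $k\ge3$ strands, modulo its centre, is the group of mapping classes of the sphere with $k+1$ marked points that fix the last point. The centre is generated by the full twist, whose exponent sum is not zero. So two braids are conjugate if and only if their images are conjugate and their exponent sums agree. Apply Theorem \ref{C}, giving the last point its own colour.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} I. Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. 560 (2011).
\bibitem{AHT} I. Agol, J. Hass, W. Thurston, \emph{The computational complexity of knot genus and spanning area}, Trans. Amer. Math. Soc. 358 (2006).
\bibitem{BRW} H. Baik, A. Rafiqi, C. Wu, \emph{Constructing pseudo-Anosov maps with given dilatations}, Geom. Dedicata 180 (2016).
\bibitem{Ba} F. Baroni, \emph{Uniformly polynomial-time classification of surface homeomorphisms}, arXiv:2402.00231.
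\bibitem{Be} F. B\'eguin, \emph{Smale diffeomorphisms of surfaces: a classification algorithm}, Discrete Contin. Dyn. Syst. 11 (2004).
\bibitem{Bel} P. Beling, \emph{Exact algorithms for linear programming over algebraic extensions}, Algorithmica 31 (2001).
\bibitem{Bell} M. Bell, \emph{The pseudo-Anosov and conjugacy problems are in NP $\cap$ co-NP}, arXiv:1410.1358.
\bibitem{BW} M. Bell, R. Webb, \emph{Polynomial-time algorithms for the curve graph}, arXiv:1609.09392.
\bibitem{BGG} J. Birman, V. Gebhardt, J. Gonz\'alez-Meneses, \emph{Conjugacy in Garside groups I}, Groups Geom. Dyn. 1 (2007).
\bibitem{BLJ} C. Bonatti, R. Langevin, with E. Jeandenans, \emph{Diff\'eomorphismes de Smale des surfaces}, Ast\'erisque 250 (1998).
\bibitem{dCH} A. de Carvalho, T. Hall, \emph{Unimodal generalized pseudo-Anosov maps}, Geom. Topol. 8 (2004).
\bibitem{CD} I. Cruz Diaz, \emph{An algorithmic classification of generalized pseudo-Anosov homeomorphisms via geometric Markov partitions}, arXiv:2405.07954.
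\bibitem{CD2} I. Cruz Diaz, \emph{Primitive geometric Markov partitions for pseudo-Anosov homeomorphisms}, arXiv:2511.19792.
\bibitem{DLR} M. Duchin, C. Leininger, K. Rafi, \emph{Length spectra and degeneration of flat metrics}, Invent. Math. 182 (2010).
\bibitem{EN} J. Erickson, A. Nayyeri, \emph{Tracing compressed curves in triangulated surfaces}, Discrete Comput. Geom. 49 (2013).
\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem{FLP} A. Fathi, F. Laudenbach, V. Po\'enaru, \emph{Thurston's work on surfaces}, Princeton University Press, 2012.
\bibitem{FL} J. Fehrenbach, J. Los, \emph{Roots, symmetries and conjugacy of pseudo-Anosov mapping classes}, arXiv:0710.2043.
\bibitem{LLL} A. Lenstra, H. Lenstra, L. Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. 261 (1982).
\bibitem{Lo} M. Lohrey, \emph{Word problems and membership problems on compressed words}, SIAM J. Comput. 35 (2006).
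\bibitem{MSTY} D. Margalit, B. Strenner, S. Taylor, S. \"O. Yurtta\c{s}, \emph{Quadratic-time computations for pseudo-Anosov mapping classes}, arXiv:2408.07596.
\bibitem{Mo} L. Mosher, \emph{The classification of pseudo-Anosovs}, London Math. Soc. Lecture Note Ser. 112 (1986).
\bibitem{PH} R. Penner, J. Harer, \emph{Combinatorics of train tracks}, Princeton University Press, 1992.
\bibitem{Sc} S. Schleimer, \emph{Polynomial-time word problems}, Comment. Math. Helv. 83 (2008).
\bibitem{Zo} A. Zorich, \emph{Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents}, Ann. Inst. Fourier 46 (1996).
\end{thebibliography}

\end{document}
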